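\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\I}{\mathfrak{I}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\sld}{\mathfrak{sl}(2,\R)}
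\newcommand{\heis}{\mathfrak{heis}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Homogeneous Lorentzian manifolds with non-compact isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a simply connected homogeneous Lorentzian manifold of arbitrary dimension. If its isotropy group is compact, then its isometries preserve a Riemannian metric. We classify the manifolds for which this is not the case, with no assumption of completeness or reductivity and no assumption on the isometry group. They form three families, of warped, Heisenberg and Schr\"odinger type. Each is constructed from linear data and a lower-dimensional homogeneous space with an invariant Riemannian metric. As a consequence, the nilpotent elements of the isotropy generate an ideal of the Killing algebra which belongs to a short list. We also decide geodesic completeness in the first family, and reduce it to that of the lower-dimensional space in the other two.
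\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

The isotropy groups of a homogeneous Riemannian manifold are compact, and much of the theory rests on this fact. In Lorentzian signature it can fail. Let $M=L/I$ be a homogeneous Lorentzian manifold, with $L$ its full isometry group. If $I$ is compact, then $L$ acts properly and preserves an auxiliary Riemannian metric, so the symmetries of $M$ are of a kind already met in Riemannian geometry. If $I$ is not compact, we say that $M$ is \emph{non-proper}. The basic problem is to find all such manifolds.

The problem arises already for left-invariant metrics on Lie groups. Chaib, Ferreira and Zeghib \cite{CFZ} found all such metrics with isotropy of positive dimension on the simply connected groups of dimension three, and sorted them by the type of the isotropy: elliptic, hyperbolic or nilpotent. Homogeneous Lorentzian $3$-manifolds are treated by Allout, Belkacem and Zeghib in \cite{ABZ}. In dimension four there are the tables of Komrakov \cite{Kom} and the list of non-reductive spaces of Fels and Renner \cite{FR}. These works go through the Lie algebras of small dimension case by case, which cannot be done in general.

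In arbitrary dimension, the known results make an assumption on the group or on the isotropy. Simple groups were studied by Kowalsky \cite{Kow} and Witte \cite{Wit}. For semisimple groups with finite center and no local factor $\mathrm{SL}(2,\R)$, a non-proper homogeneous space is locally the product of a space of constant curvature and a Riemannian one \cite{ADZ,DMZ}. Irreducible isotropy forces constant curvature \cite{Ze04}. Alekseevsky, Chrysikos and Galaev \cite{ACG} treat reductive groups with totally reducible isotropy. Greenwood and Leistner \cite{GL} show that, in dimension at least four, an Ambrose--Singer connection with indecomposable, non-irreducible holonomy exists only on plane waves. Adams \cite{Ad} described the simply connected groups which have a locally faithful isometric action on some Lorentzian manifold with a non-proper orbit map, but this concerns the groups and not the manifolds.

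These results leave open the general case, in which the group has a radical and the isotropy has a nilpotent ideal. This is the case of plane waves and of the non-reductive spaces. In this article we classify all simply connected non-proper homogeneous Lorentzian manifolds.

\subsection{Three families}\label{ss:families}

We call a pair of Lie algebras $\I\subset\LL$ \emph{closed} if $\I$ generates a closed subgroup of the simply connected group of $\LL$. A closed pair with an $\I$-invariant Lorentzian product on $\LL/\I$ defines a simply connected homogeneous Lorentzian manifold. A \emph{Riemannian pair} is a closed pair $(\fl,\fk)$, not necessarily effective, such that $\ad\fk$ preserves a Euclidean product on $\fl$. We write $x\wedge y$ for the skew endomorphism $z\mapsto\la y,z\ra x-\la x,z\ra y$.

\subsubsection*{Warped type}
Take a Riemannian pair $(\fl,\fk)$ with an invariant Euclidean product on $\fl/\fk$, and a Minkowski space $T$ with $\dim T\ge2$. Take $c\in\R$, $\xi\in\fl$, and a character $\chi$ of $\fl$ vanishing on $\fk$, such that
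\begin{equation}\label{eq:W}
c\chi=0,\qquad [X,\xi]=2\chi(X)\xi\ \text{ for } X\in\fl,\qquad \xi=0\ \text{ if }\dim T\ge3.
\end{equation}
Put $\LL=\fl\oplus\so(T)\oplus T$ and $\I=\fk\oplus\so(T)$. Here $\so(T)$ commutes with $\fl$ and acts on $T$ as usual, and
\[
[X,t]=\chi(X)t,\qquad [t,t']=c\,t\wedge t'+\vol(t,t')\,\xi\qquad (X\in\fl,\ t,t'\in T),
\]
where $\vol$ is an area form of $T$ when $\dim T=2$. The product on $\LL/\I=\fl/\fk\oplus T$ is the orthogonal sum. If $\xi=0$, this is a warped product of a Riemannian homogeneous space and a Lorentzian space form.

\medskip
The other two families need two definitions. A \emph{base} consists of a Riemannian pair $(\fy,\fk)$, an invariant Lorentzian product $g_0$ on $\fy/\fk$, and elements $Z,Q\in\fy$ such that, for the linear form $\theta=g_0(Z,\cdot)$ on $\fy$,
\[
\R Z\text{ is an ideal},\quad \fm=\ker\theta\text{ is a subalgebra},\quad \theta(Z)=0,\quad\theta(Q)=1,\quad[\fk,Q]=0.
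\]
It defines a homogeneous Lorentzian manifold $Y$ with a lightlike Killing field $Z$, and the group of $\fy$ also preserves a Riemannian metric on $Y$. We define characters $\chi$ of $\fy$ and $\alpha$ of $\fm$ by $[X,Z]=\chi(X)Z$ and $\alpha(X)=\theta([X,Q])$. Both vanish on $\fk$ and on $Z$.

Next, let $\fb$ be any Lie algebra with an ideal $\R Z$, $[X,Z]=\chi(X)Z$. A representation $\rho$ of $\fb$ on a symplectic space $(U,\omega)$ is \emph{admissible} if $\rho(Z)=0$ and
\begin{equation}\label{eq:adm}
\omega(\rho(X)u,u')+\omega(u,\rho(X)u')=\chi(X)\,\omega(u,u').
\end{equation}
We then denote by $\fb\ltimes_\omega U$ the space $\fb\oplus U$ with $[X,u]=\rho(X)u$ and $[u,u']=\omega(u,u')Z$. It is a Lie algebra, being the quotient of the semidirect product of $\fb$ with the Heisenberg algebra $U\oplus\R Z'$ by the ideal $\R(Z-Z')$.

\subsubsection*{Heisenberg type}
Take a base and
\begin{itemize}
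\item an admissible representation $\rho$ of $\fy$ on $(U,\omega)$, with $U\ne0$;
\item a $\rho(\fm)$-invariant Lagrangian subspace $\fn\subset U$ on which $\omega(n,\rho(Q)n)$ is positive definite;
\item a \emph{twist}, that is, a linear map $\sigma:U\to\fm$ (possibly zero) with $\sigma(\fn)=0$, $\rho\circ\sigma=0$ and
\[
(X\cdot\sigma)(u):=[X,\sigma u]-\sigma(\rho(X)u)-\alpha(X)\sigma u\ \in\ \R Z\qquad(X\in\fm,\ u\in U).
\]
\end{itemize}
Define $\tau:\fm\to U$ by $(X\cdot\sigma)(u)=\omega(u,\tau X)Z$. Let $\LL=\fy\oplus U$ have the bracket of $\fm\ltimes_\omega U$ on $\fm\oplus U$, and
\begin{equation}\label{eq:H}
[Q,u]=\rho(Q)u+\sigma u,\qquad [Q,X]=[Q,X]_\fy+\tau X\qquad(u\in U,\ X\in\fm).
\end{equation}
Put $\I=\fk\oplus\fn$ and $\fw=\rho(Q)\fn$. On $\LL/\I=\fy/\fk\oplus\fw$ take the orthogonal sum of $g_0$ and of the Euclidean product $|\rho(Q)n|^2=\omega(n,\rho(Q)n)$.

\subsubsection*{Schr\"odinger type}
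Take a base in which $[X,Q]=-\chi(X)Q$ for all $X\in\fm$, and a number $\kappa>0$. Take a Euclidean space $W_0$ (possibly zero) and a representation $\rho$ of $\fm$ on $W_0$ such that $\rho(Z)=0$ and each $\rho(X)-\frac12\chi(X)$ is skew. Let $\se,\sh,\sff$ be the standard basis of $\sld$, and $\eps_+,\eps_-=\sff\eps_+$ that of $\R^2$. On $U=\R^2\otimes W_0$ take $\omega=\det\otimes\la\,,\ra$, and put
\[
\LL=(\sld\oplus\fm)\ltimes_\omega U,\qquad \fn=\R(\se-\kappa Z)\oplus(\eps_+\otimes W_0),\qquad \I=\fk\oplus\fn.
\]
We embed $\fy$ in $\LL$ by $Q\mapsto\sff$ and $X\mapsto X+\frac12\chi(X)\sh$ for $X\in\fm$. Put $\fw=\R\sh\oplus(\eps_-\otimes W_0)$. On $\LL/\I=\fy/\fk\oplus\fw$ take the orthogonal sum of $g_0$, of $|\sh|^2=2\kappa$, and of the product of $W_0$.

\subsection{Strategy and methods}

As in \cite{CFZ}, we work with the Lie algebra $\LL$ of the isometry group and divide the analysis by the type of the isotropy algebra $\I$. This algebra is algebraic, so it is either reductive or has a non-zero ideal $\fn$ of nilpotent elements. The reductive case is short and gives the warped type. It is close to known results \cite{ADZ,ACG}.

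The main work is the case $\fn\ne0$. We first find an invariant foliation by lightlike hypersurfaces. That non-compact isotropy produces such hypersurfaces is a principle we take from \cite{Ze04}; see also \cite{GL}. The new point is the following. The Killing fields which are tangent to the lightlike direction along one leaf form an abelian algebra $\fa$, and for $Q$ transverse to the leaf, $x\cdot y=[x,[Q,y]]$ is a commutative product on $\fa$. The Jacobi identity determines this product in terms of one linear form $\lambda$ and one symmetric bilinear form. If $\lambda=0$ we obtain a Heisenberg ideal. If $\lambda\neq0$ the product has an idempotent, which gives a copy of $\sld$. In both cases the annihilator of the product turns out to be an ideal $\R Z$ of $\LL$, and the base can then be split off.

\subsection{Main results}

From now on $M$ is a simply connected homogeneous Lorentzian manifold. Its \emph{Killing algebra} is the Lie algebra of its isometry group.

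\begin{theorem}\label{thm:main}
The manifold $M$ is non-proper if and only if it is isometric to a space of warped, Heisenberg or Schr\"odinger type. In that case the data can be chosen so that $\LL$ is the Killing algebra of $M$, or an ideal of codimension one in it.
\end{theorem}

\begin{theorem}\label{thm:complete}
A space of warped type is geodesically complete if and only if $\chi=0$. A space of Heisenberg or Schr\"odinger type is geodesically complete if and only if its base $Y$ is.
\end{theorem}

The first corollary may be compared with the list of isometry algebras of compact Lorentzian manifolds \cite{AS,Ze98}. We write $\heis_{2d+1}$ for the Heisenberg algebra, with $\heis_1=\R$.

\begin{corollary}\label{cor:ideal}
The ideal $\fj$ of the Killing algebra of $M$ generated by the nilpotent elements of the isotropy is one of those in Table \ref{tab}.
\end{corollary}

\begin{table}[ht]
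\small
\begin{tabular}{llll}\toprule
Type & Isotropy & Ideal $\fj$ & Complete iff\\ \midrule
warped, $\dim T=2$ & $\so(1,1)\oplus\fk$ & $0$ & $\chi=0$\\
warped, $\dim T=m+1\ge3$ & $\so(1,m)\oplus\fk$ & $\so(1,m+1)$, $\so(2,m)$, & $\chi=0$\\
 & & or $\so(1,m)\ltimes\R^{1,m}$ & \\
Heisenberg & $\fk\ltimes\fn$ & $\heis_{2d+1}\oplus\R^r$, $d\ge1$, $r\geq 0$ & $Y$ is complete\\
Schr\"odinger & $\fk\ltimes\fn$ & $\sld\ltimes\heis_{2d+1}$, $d\ge0$ & $Y$ is complete\\ \bottomrule
\end{tabular}\smallskip
\caption{The non-proper homogeneous Lorentzian manifolds.}\label{tab}
\end{table}

\begin{corollary}\label{cor:null}
If the isotropy algebra of $M$ is not totally reducible on the tangent space, then $M$ has a nowhere vanishing lightlike Killing field, with integrable orthogonal distribution, which spans an ideal of the Killing algebra. This applies whenever the isotropy algebra has no invariant complement in the Killing algebra.
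\end{corollary}

\begin{corollary}\label{cor:groups}
Suppose that a Lie group $G$ acts transitively and isometrically on $M$, for instance that $M=G$ with a left-invariant metric. If the Lie algebra of $G$ has no subalgebra of codimension one, then either the isometry group of $M$ preserves a Riemannian metric, or $M$ is the direct product of a Riemannian homogeneous space and a Lorentzian space form of dimension at least three.
\end{corollary}

Riemannian pairs and their representations remain as parameters in Theorem \ref{thm:main}. Such parameters are unavoidable, since one can multiply any example by a Riemannian homogeneous space. The list also has repetitions: anti-de Sitter space, for example, is of both warped and Schr\"odinger type. We do not determine when two sets of data give isometric spaces.

\section{Preliminaries}

Fix $o\in M$. Let $L$ be the isometry group, $I$ the stabilizer of $o$, and $\LL$, $\I$ their Lie algebras. We regard $\LL$ as an algebra of Killing fields and put $V=T_oM=\LL/\I$. We identify $\I$ with its image in $\so(V)$, so that $N(X(o))=[N,X](o)$ for $N\in\I$ and $X\in\LL$. The map $X\mapsto(\nabla X(o),X(o))$ is an embedding of $\I$-modules
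\begin{equation}\label{eq:jet}
\LL\hookrightarrow\so(V)\oplus V.
\end{equation}

\subsection{The isotropy algebra}

The first lemma extends the argument used in \cite{CFZ} for discrete isotropy.

\begin{lemma}\label{lem:alg}
The group $I$ has finite index in a real algebraic subgroup of $\mathrm O(V)$.
\end{lemma}

\begin{proof}
The automorphisms of $\LL$ which preserve $\I$ and the product on $\LL/\I$ form a real algebraic group. Since $M$ is simply connected, it is the quotient of the simply connected group of $\LL$ by the connected subgroup of $\I$. So each of these automorphisms induces an isometry fixing $o$. Conversely, each element of $I$ induces such an automorphism. Thus $I\subset\mathrm O(V)$ is the image of a real algebraic group by an algebraic homomorphism, and has finite index in its Zariski closure.
\end{proof}

\begin{lemma}\label{lem:iso}
If $I$ is not compact, one of the following holds.
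\begin{enumerate}
\item[(a)] $\I=\so(T)\oplus\fk$, where $T\subset V$ is Lorentzian, $\dim T\ge2$, and $\fk\subset\so(T^\perp)$.
\item[(b)] There is an orthogonal decomposition $V=(\R p\oplus\R q)\oplus W\oplus E$, with $p,q$ lightlike, $\la p,q\ra=1$ and $W\ne0$, such that $\I=\fr\ltimes\fn$. Here $\fn=\{N_w=w\wedge p: w\in W\}$, and $\fr=\fk$ or $\fr=\R A\oplus\fk$, with $A=p\wedge q$ and $\fk\subset\so(W)\oplus\so(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Mo56}, the algebraic Lie algebra $\I$ is $\fr\ltimes\fn$, where $\fn$ consists of nilpotent elements and $\fr$ is algebraic and totally reducible. By \cite{Mo55}, $\fr$ is stable under a Cartan involution of $\so(V)$. So there are a timelike vector $e$ and a subspace $W'\subset e^\perp$ with $\fr=(\fr\cap\so(e^\perp))\oplus(e\wedge W')$. Put $T=\R e\oplus W'$. The subspace $e\wedge W'$ generates $\so(T)$, and $\fr\cap\so(e^\perp)$ preserves $W'$. Hence $\fr=\so(T)\oplus\fk$ with $\fk\subset\so(T^\perp)$.

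If $\fn=0$, then $\dim T\ge2$, because $I$ is closed, non-compact, and has finitely many components. This is (a). If $\fn\ne0$, then $\fn$ kills a unique lightlike line $\R p$ and is contained in $p^\perp\wedge p$. The algebra $\fr$ preserves this line, so $\dim T\le2$, and $p\in T$ if $\dim T=2$. The algebra $\fk$ kills $e$ and $p$. Choosing $q$ in the span of $e$ and $p$ gives (b).
\end{proof}

By \eqref{eq:jet}, in both cases $\ad\fk$ preserves a Euclidean product on $\LL$. Likewise $\ad A$ is diagonalizable with eigenvalues in $\{-1,0,1\}$ if $A=p\wedge q$ belongs to $\I$.

\subsection{Three algebraic facts}

We use two classical results on a finite-dimensional real Lie algebra $\LL$.

\smallskip\noindent\emph{Lie's theorem} (see \cite{Hof}). If $\FF\subset\LL$ is a subalgebra of codimension one, there is a homomorphism $\pi$ from $\LL$ to the algebra $\sld$ of vector fields $(a+bt+ct^2)\partial_t$ such that $\FF$ is the preimage of the fields vanishing at $t=0$.

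\smallskip\noindent\emph{Morozov's lemma} \cite[Ch.~III, \S11]{Jac}. If $[\sh,\se]=2\se$ and $\sh\in[\se,\LL]$, there is $\sff\in\LL$ with $[\se,\sff]=\sh$ and $[\sh,\sff]=-2\sff$.

\smallskip
The third fact identifies the invariant products.

\begin{lemma}\label{lem:metric}
Let $V_0$ be a vector space with a vector $p$ and a non-zero linear form $\theta$, $\theta(p)=0$. Let $(W,(\,,))$ be a Euclidean space. For $w\in W$, define an endomorphism of $V_0\oplus W$ by
\begin{equation}\label{eq:N}
N_w(x+w')=\theta(x)w-(w,w')p.
\end{equation}
Let $g$ be a symmetric bilinear form with $g(p,\cdot)=\theta$ on $V_0$. Then all $N_w$ are skew for $g$ if and only if $V_0\perp W$ and $g=(\,,)$ on $W$.
\end{lemma}

\begin{proof}
Skewness on $V_0\times W$ reads $\theta(x)g(w,w')=(w,w')\theta(x)$, that is, $g=(\,,)$ on $W$. On $V_0\times V_0$ it reads $\theta(x)g(w,x')+\theta(x')g(w,x)=0$, that is, $V_0\perp W$. Skewness on $W\times W$ follows from $p\perp W$.
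\end{proof}

\section{The three families are well defined}\label{sec:def}

Closedness of pairs plays no role until Section \ref{sec:global}.

\begin{proposition}\label{prop:def}
In each family, $\LL$ is a Lie algebra, $\I$ is a subalgebra, and the Lorentzian product is $\I$-invariant. The image of $\I$ in $\so(\LL/\I)$ contains an unbounded one-parameter group's generator.
\end{proposition}

We prove this type by type. The last assertion will be clear in each case.

\subsection{Warped type}
The Jacobi identity on $T\times T\times T$ is empty if $\dim T=2$, and is that of the Killing algebra of a space form if $\dim T\ge3$. For $X\in\fl$ and $t,t'\in T$ it reads
\begin{equation}\label{eq:JW}
\vol(t,t')[X,\xi]=2\chi(X)\big(c\,t\wedge t'+\vol(t,t')\xi\big),
\end{equation}
which follows from \eqref{eq:W}. The remaining cases, and the invariance of the product, are immediate.

\subsection{Heisenberg type}\label{ss:defH}
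Since $\fm\ltimes_\omega U$ is a Lie algebra of codimension one in $\LL$, only the triples containing $Q$ once have to be checked. Let $X,X'\in\fm$ and $u,u'\in U$. Expanding by \eqref{eq:H} and separating the components in $\fy$ and in $U$, the Jacobi identity becomes:
\begin{enumerate}
\item[(J1)] for $(Q,X,u)$: $\rho([Q,X]_\fy)=[\rho(Q),\rho(X)]$, and $(X\cdot\sigma)(u)=\omega(u,\tau X)Z$;
\item[(J2)] for $(Q,u,u')$: identity \eqref{eq:adm} for $\rho(Q)$, and $\omega(u,u')\tau Z=\rho(\sigma u)u'-\rho(\sigma u')u$;
\item[(J3)] for $(Q,X,X')$: the Jacobi identity of $\fy$ for this triple, and
\[
\tau[X,X']=(\rho(X)-\alpha(X))\tau X'-(\rho(X')-\alpha(X'))\tau X.
\]
\end{enumerate}
Now (J1) holds by definition. Since $\rho\circ\sigma=0$, \eqref{eq:adm} gives $\chi\circ\sigma=0$. Thus $Z\cdot\sigma=0$ and $\tau Z=0$, which gives (J2). For (J3), note that the formula defining $X\cdot\sigma$ is a representation of $\fm$ on $\operatorname{Hom}(U,\fm)$. By \eqref{eq:adm}, $X$ sends the map $\omega(\cdot,v)Z$ to $\omega(\cdot,(\rho(X)-\alpha(X))v)Z$. So the identity for $\tau$ is just $[X,X']\cdot\sigma=X\cdot(X'\cdot\sigma)-X'\cdot(X\cdot\sigma)$.

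The form $\omega(n,\rho(Q)n')$ is symmetric on $\fn$, by \eqref{eq:adm}. As it is definite, $U=\fn\oplus\fw$. Since $X\cdot\sigma$ vanishes on $\fn$, the map $\tau$ takes values in $\fn$. Since moreover $\rho(\fk)$ commutes with $\rho(Q)$ and preserves $\omega$ and $\fn$, the algebra $\fk$ preserves the two summands of $\LL/\I$ and their products. For $n,n'\in\fn$ and $X\in\fy$ we have, modulo $\I$,
\[
[n,X]\equiv-\theta(X)\rho(Q)n,\qquad [n,\rho(Q)n']=\omega(n,\rho(Q)n')Z.
\]
So $n$ acts by \eqref{eq:N} with $p=Z$ and $w=-\rho(Q)n$, and Lemma \ref{lem:metric} applies.

\subsection{Schr\"odinger type}\label{ss:defS}
The representation of $\sld\oplus\fm$ on $U$ is admissible, so $\LL$ is a Lie algebra. We have $\LL=\fy\oplus\fn\oplus\fw$, and $\fk$ preserves the three summands and the products. Let $N=\se-\kappa Z$, $n=-\eps_+\otimes w$ and $\widehat X=X+\frac12\chi(X)\sh$. Then
\begin{align*}
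[N,\sff]&=\sh, & [N,\widehat X]&=-\chi(X)N, & [N,\sh]&=-2N-2\kappa Z, & [N,\eps_-\otimes w']&\in\fn,\\
[n,\sff]&=\eps_-\otimes w, & [n,\widehat X]&\in\fn, & [n,\sh]&\in\fn, & [n,\eps_-\otimes w']&=-\la w,w'\ra Z.
\end{align*}
So $\fn$ acts on $\LL/\I$ by \eqref{eq:N} with $p=Z$, and Lemma \ref{lem:metric} applies again. This proves Proposition \ref{prop:def}. \qed

\section{Totally reducible isotropy}\label{sec:red}

We assume that case (a) of Lemma \ref{lem:iso} holds, and show that $(\LL,\I)$ is of warped type.

\subsection{Case $\dim T=2$}
Let $A=p\wedge q$ span $\so(T)$, and let $\LL_i$ be the eigenspaces of $\ad A$. Since $A$ is central in $\I$, the spaces $\LL_{\pm1}$ are lines $\R e_\pm$, and we identify their sum with $T$. The subalgebra $\LL_0$ acts on them by characters $\chi_\pm$, with $\chi_\pm(A)=\pm1$ and $\chi_\pm(\fk)=0$. Put $\fl=\ker(\chi_+-\chi_-)$ and $\chi=\chi_+|_\fl$. Then $\LL_0=\fl\oplus\so(T)$ and $\fk\subset\fl$. Since $[e_+,e_-]\in\LL_0$, the bracket on $T$ has the required form for some $c\in\R$ and $\xi\in\fl$. The Jacobi identity \eqref{eq:JW} then gives \eqref{eq:W}.

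\subsection{Case $\dim T\ge3$}
Now $\so(T)$ is semisimple. As an $\so(T)$-module, $\LL=\fl\oplus\fj$, where $\fl$ is the centralizer of $\so(T)$ and $\fj=[\so(T),\LL]\simeq\so(T)\oplus T$. The module $\Lambda^2T\simeq\so(T)$ has no trivial quotient, so $[\fj,\fj]\subset\fj$. Clearly $[\fl,\fj]\subset\fj$, so $\fj$ is an ideal.

The pair $(\fj,\so(T))$ defines a locally homogeneous Lorentzian manifold with isotropy $\so(T)$. It has constant curvature, and by dimension $\fj$ is its whole algebra of local Killing fields. So we can choose the complement $T$ in $\fj$ with $[t,t']=c\,t\wedge t'$. The algebra $\fl$ acts on $\fj$ by derivations which kill $\so(T)$. If $c\ne0$, then $\fj$ is semisimple and these derivations are inner. They vanish, because $\so(T)$ has trivial centralizer in $\fj$. If $c=0$, they preserve the radical $T$ and act on it by scalars $\chi(X)$, by Schur's lemma. Here $\chi(\fk)=0$, since $\fk$ acts trivially on $T\subset V$.

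In both cases the image of $\fl$ in $V$ is the space of vectors killed by $\so(T)$, which is $T^\perp$. So the product is the required one.

\section{Isotropy with a nilpotent ideal}\label{sec:nil}

In Sections \ref{sec:nil}--\ref{sec:S}, $\LL$ is the Lie algebra of \emph{any} connected transitive group of isometries of $M$ whose isotropy algebra $\I$ is as in Lemma \ref{lem:iso}(b). We fix $Q\in\LL$ with $Q(o)=q$ and $[\fk,Q]=0$. This is possible because $\LL$ is a totally reducible $\fk$-module.

\subsection{The lightlike foliation}

\begin{proposition}\label{prop:flag}
The space $\FF=\{X\in\LL: X(o)\in p^\perp\}$ is a subalgebra. It has an abelian ideal $\fa$ such that $\fa\cap\I=\fn$, $\fa(o)=\R p$ and $[\fa,\LL]\subset\FF$.
\end{proposition}

\begin{proof}
Suppose first that $A\in\I$, and let $\LL_i$ be the eigenspaces of $\ad A$. The eigenvalue of $A$ is $0$ on $\fr$, $W$ and $E$, it is $1$ on $\fn$ and $p$, and it is $-1$ on $q$. So $\FF=\LL_0\oplus\LL_1$, and $\fa=\LL_1$ has the required properties.

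Suppose now that $\fr=\fk$. The stabilizer of $o$ in our group is connected, since $M$ is simply connected. So $p$ extends to an invariant vector field $P$, and $\R p\oplus W$ extends to an invariant distribution $\mathcal W$. We claim that
\begin{equation}\label{eq:kundt}
\nabla_PP=0,\qquad \nabla_XP\in\R P\quad\text{for }X\perp P.
\end{equation}
By homogeneity it suffices to check this at $o$. The endomorphism $S=\nabla P(o)$ commutes with $\fn$ and has image in $p^\perp$. For $0\ne w\in W$ we get $Sw=SN_wq=N_wSq\in\R p$, and then $|w|^2Sp=-SN_ww=-N_wSw=0$. For $e\in E$ we have $\fn Se=0$, so $Se\in\R p\oplus E$. Next, $\Phi(x,y)=\nabla_xy\bmod\mathcal W$ is an invariant tensor, defined for $x\in V$ and $y\in\mathcal W_o$. Since $\fn$ acts trivially on $V/\mathcal W_o$,
\[
0=\Phi(N_we,w)+\Phi(e,N_ww)=-|w|^2\,\Phi(e,p).
\]
So $Se\in\R p\oplus W$ as well. Hence $Se\in\R p$, and \eqref{eq:kundt} follows.

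By \eqref{eq:kundt}, $\la\nabla_XX',P\ra=0$ for vector fields $X,X'\perp P$. So $P^\perp$ is tangent to an invariant foliation, and $\FF$ is the subalgebra of fields tangent to the leaf $\mathcal F$ through $o$. Also by \eqref{eq:kundt}, the flow of $P$ preserves the degenerate metric of $\mathcal F$. The local quotient of $\mathcal F$ by this flow is therefore Riemannian, and $\FF$ acts on it by Killing fields. Let $\fa$ be the kernel of this action.

A Killing field is determined by its $1$-jet. On $p^\perp/\R p$, the algebra $\fn$ acts trivially and $\fk$ faithfully, so $\fa\cap\I=\fn$. We have $\fa(o)\subset\R p$. Equality holds, because if $X(o)=w$ then $[N_w,X]\in\fa$ has value $-|w|^2p$.

On $\mathcal F$ near $o$, an element of $\fa$ is $fP$ for a function $f$, and $Pf=0$ because it commutes with $P$. So the bracket of two elements of $\fa$ vanishes on a piece of $\mathcal F$. Its derivative at $o$ is then skew of rank at most one, hence zero, and the bracket is zero. Finally, for $x\in\fa$ and $X\in\LL$ we have $\la P,[x,X]\ra=x\la P,X\ra$. This vanishes at $o$, since $P\la P,X\ra=\la\nabla_PP,X\ra+\la P,\nabla_PX\ra=0$.
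\end{proof}

\subsection{A commutative product}

Define a character $\alpha$ of $\FF$ by $[X,Q]\equiv\alpha(X)Q\bmod\FF$. It vanishes on $\fa$. For $x,y\in\fa$ put
\[
x\cdot y=[x,[Q,y]],\qquad \lambda(x)=-\alpha([x,Q]).
\]
By Proposition \ref{prop:flag}, $x\cdot y\in\fa$, and the product depends only on $Q$ modulo $\FF$. It is commutative, since $x\cdot y-y\cdot x=[Q,[x,y]]=0$. Observe that
\begin{equation}\label{eq:mult}
[[z,Q],y]=z\cdot y\quad(y,z\in\fa),\qquad (N_w\cdot N_{w'})(o)=\la w,w'\ra p.
\end{equation}
Let $\pi$ be given by Lie's theorem for $\FF$, and put $\fc=\ker\pi$. This is an ideal of $\LL$ contained in $\FF$.

\begin{proposition}\label{prop:product}
The annihilator $\{x\in\fa:x\cdot\fa=0\}$ is a line $\R Z$ normalized by $\FF$, with $Z(o)=p$ and $\lambda(Z)=0$. There is a symmetric bilinear form $\beta$ on $\fa$ with $\beta(N_w,N_{w'})=\la w,w'\ra$ and
\begin{equation}\label{eq:product}
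x\cdot y=\tfrac12\big(\lambda(x)y+\lambda(y)x\big)+\beta(x,y)Z.
\end{equation}
Moreover $\ker\lambda=\fa\cap\fc$, and $\pi$ is onto if $\lambda\ne0$.
\end{proposition}

\begin{proof}
For $X\in\FF$, the Jacobi identity gives
\begin{equation}\label{eq:der}
[X,x\cdot y]=[X,x]\cdot y+x\cdot[X,y]+\alpha(X)\,x\cdot y.
\end{equation}
So $\FF$ normalizes the annihilator. Taking $X=[z,Q]$ and using \eqref{eq:mult}, we get
\[
z\cdot(x\cdot y)=(z\cdot x)\cdot y+x\cdot(z\cdot y)-\lambda(z)\,x\cdot y.
\]
Exchange $x$ and $z$ and add the two identities. The result is
\[
2(x\cdot z)\cdot y=\lambda(z)\,x\cdot y+\lambda(x)\,z\cdot y.
\]
Thus $x\cdot z-\frac12(\lambda(x)z+\lambda(z)x)$ lies in the annihilator. For $x=z=N_w$ this element has value $|w|^2p$ at $o$. On the other hand, by \eqref{eq:mult} the annihilator meets the hyperplane $\fn$ of $\fa$ trivially. So it is a line $\R Z$ with $Z(o)=p$. This gives \eqref{eq:product} and the values of $\beta$ on $\fn$. Taking $y=Z$ and $0\ne x\in\fn$ in \eqref{eq:product} gives $\lambda(Z)=0$.

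For $x\in\fa$ we have $\alpha(x)=0$, so $\pi(x)=s\,t^2\partial_t$ for some $s\in\R$. The field $\pi(Q)$ does not vanish at $0$, so $\lambda(x)$ is $s$ times a non-zero constant. Finally, $t^2\partial_t$ and $\pi(Q)$ generate $\sld$.
\end{proof}

We write $\fj$ for the ideal of $\LL$ generated by $\fn$. It contains $\fa$, since $\fa=\fn+\fn\cdot\fn$.

\section{$\lambda=0$: Heisenberg type}\label{sec:H}

\subsection{The ideal $\fj$}

\begin{proposition}\label{prop:Hideal}
If $\lambda=0$, then $\R Z$ is an ideal of $\LL$. Moreover $\fj\subset\fc$, $[\fj,\fj]=\R Z$ and $[Z,\fj]=0$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:product}, $\fa$ is an ideal of $\fc$ and $\fa\cdot\fa=\R Z$. Put $\varphi_t=e^{t\ad Q}$ and $\fa_t=\varphi_t(\fa)$. Each $\fa_t$ is an abelian ideal of $\fc$. Let $t\ne0$ be small.

As $t\to0$, the map $\fn\to\LL/\fa$ given by $x\mapsto t^{-1}\varphi_t(x)$ tends to $x\mapsto[Q,x]$. The limit is injective, because $[Q,N_w](o)=-w$. Hence $\varphi_t(\fn)\cap\fa=0$, and $\dim(\fa\cap\fa_t)\le1$. But $\fa\cap\fa_t$ contains $[\fa,\fa_t]$, which is not zero since $[N_w,\varphi_tN_w]=t|w|^2Z+O(t^2)$. So $\fa\cap\fa_t$ is a line $\R y$, and it is an ideal of $\fc$.

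For $z\in\fa$ we have $[z,Q]\in\fc$, so $z\cdot y\in\R y\cap\R Z$ by \eqref{eq:mult}. If $y\notin\R Z$, then $y$ would lie in the annihilator, which is absurd. Thus $\fa\cap\fa_t=\R Z$. It follows that $\varphi_{-t}(\R Z)=\fa_{-t}\cap\fa=\R Z$. So $Q$ normalizes $\R Z$, and $\R Z$ is an ideal.

We now have $[\fa_s,\fa_t]\subset\R Z$ and $[Z,\fa_t]=0$ for all small $s,t$. Differentiating, the space $\fj'=\sum_i(\ad Q)^i\fa$ satisfies $[\fj',\fj']=\R Z$ and $[Z,\fj']=0$. It is invariant under $Q$. It is also invariant under $\FF$, by induction on $i$, since $[\FF,Q]\subset\R Q+\FF$. So $\fj'=\fj$, and $\fj\subset\fc$ because $\fc$ is an ideal.
\end{proof}

\subsection{The base}

\begin{proposition}\label{prop:H}
If $\lambda=0$ and $\fr=\fk$, then $(\LL,\I)$ is of Heisenberg type.
\end{proposition}

\begin{proof}
Put $U=\fn\oplus[Q,\fn]\subset\fj$, and define $\omega$ by $[u,u']=\omega(u,u')Z$. The subspace $\fn$ is isotropic, and $\omega(n,[Q,n'])=\beta(n,n')$. So $\omega$ is symplectic and $\fn$ is Lagrangian. The space $U\oplus\R Z=\fa+[Q,\fa]$ is normalized by $\FF$, again because $[\FF,Q]\subset\R Q+\FF$. Let
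\[
\fm=\{X\in\FF:[X,U]\subset U\},\qquad \fy=\R Q\oplus\fm.
\]
The subalgebra $\fm$ contains $\fk$ and $Z$, and it preserves $\fn=U\cap\fa$. For $X\in\FF$, the $Z$-component of $\ad X|_U$ equals $\omega(u,\cdot)$ for a unique $u\in U$, and then $X-u\in\fm$. Hence $\FF=\fm\oplus U$ and $\LL=\fy\oplus U$.

Let $[\,,]_\fy$ be the $\fy$-component of the bracket on $\fy$. For $X\in\fy$, let $\rho(X)u$ be the $U$-component of $[X,u]$. Then $\rho|_\fm$ is admissible and $\FF=\fm\ltimes_\omega U$. The remaining brackets have the form \eqref{eq:H} for some linear maps $\sigma:U\to\fy$ and $\tau:\fm\to U$. We have $\sigma(\fn)=0$, since $[Q,\fn]\subset U$. As $[Q,U]\subset\fj\subset\FF$, the map $\sigma$ takes values in $\fm\cap\fj$. So $[\sigma u,U]\subset U\cap\R Z=0$, that is, $\rho\circ\sigma=0$.

The Jacobi identity of $\LL$ now gives (J1)--(J3) of Subsection \ref{ss:defH}. They show that $\fy$ is a Lie algebra, that $\rho$ is an admissible representation of it, and that $\sigma$ is a twist whose associated map is $\tau$. The action of $\fk$ on $\fy$ is the restriction of its action on $\LL$, so it preserves a Euclidean product.

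Let $g_0$ be the restriction of the metric to $\fy/\fk\subset V$. It is Lorentzian, since $Z(o)=p$ and $Q(o)=q$, and the kernel of $g_0(Z,\cdot)$ is $\fy\cap\FF=\fm$. So we have a base. By Subsection \ref{ss:defH} and Lemma \ref{lem:metric}, the metric on $V$ is the required one.
\end{proof}

\section{$\lambda\ne0$: Schr\"odinger type}\label{sec:S}

\begin{proposition}\label{prop:S}
If $\lambda\ne0$, then $\R Z$ is an ideal of $\LL$, and $\fj\simeq\sld\ltimes\heis_{2d+1}$ with $d=\dim W-1$. If moreover $\fr=\fk$, then $(\LL,\I)$ is of Schr\"odinger type.
\end{proposition}

\begin{proof}
Let $\fn_0=\fn\cap\ker\lambda$. Let $N\in\fn$ be $\beta$-orthogonal to $\fn_0$, with $\lambda(N)=2$. Put
\[
\kappa=\tfrac12\beta(N,N)>0,\qquad \se=N+\kappa Z,\qquad \sh=[\se,Q].
\]
By \eqref{eq:mult}, $[\sh,y]=\se\cdot y=N\cdot y$ for $y\in\fa$. So \eqref{eq:product} gives
\begin{equation}\label{eq:weights}
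[\sh,\se]=2\se,\qquad [\sh,y]=y\ \text{ for }y\in\fn_0,\qquad[\sh,Z]=0.
\end{equation}
The algebra $\fk$ commutes with $Q$ and $Z$. It therefore preserves $\lambda$ and $\beta$, and commutes with $N$, $\se$ and $\sh$. Morozov's lemma, applied in the centralizer of $\fk$, gives $\sff$ such that $\se,\sh,\sff$ is the standard basis of a copy of $\sld$ commuting with $\fk$.

Write $\sff=sQ+X$ with $X\in\FF$. Then $\sh=s\sh+[\se,X]$. Since $\alpha(\sh)=-2$ and $\alpha(\fa)=0$, we get $s=1$. So we may use $\sff$ in place of $Q$ in the product on $\fa$. Since $\pi(\se)\ne0$, we have $\LL=\sld\ltimes\fc$.

As $\fc\subset\FF$, we have $[\se,\fc]\subset\fa\cap\fc=\fn_0\oplus\R Z$, and so $(\ad\se)^2\fc=0$. The $\sld$-module $\fc$ is therefore a sum of trivial and two-dimensional modules. Write
\[
\fc=\fm\oplus U_+\oplus U_-,
\]
where $\fm$ is the centralizer of $\sld$ in $\LL$, and $U_\pm$ has $\sh$-weight $\pm1$. We have $U_+=[\se,\fc]\subset\fn_0\oplus\R Z$. By \eqref{eq:weights}, $U_+=\fn_0$ and $Z\in\fm$. Also $\fk\subset\fm$.

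Let $W_0=(\fn_0,\beta)$. Identify $U=U_+\oplus U_-$ with $\R^2\otimes W_0$ by $\eps_+\otimes y=y$ and $\eps_-\otimes y=[\sff,y]$. The brackets $[U_+,U_+]$ and $[U_-,U_-]$ vanish, since $\fc$ has no weight $\pm2$. By \eqref{eq:product}, $[y,[\sff,y']]=\beta(y,y')Z$ for $y,y'\in\fn_0$. Thus $[u,u']=\omega(u,u')Z$ with $\omega=\det\otimes\beta$.

The element $Z$ commutes with $\sld$ and with $U_+$, hence with $U$. It is normalized by $\fm\subset\FF$. So $\R Z$ is an ideal, say $[X,Z]=\chi(X)Z$. The algebra $\fm$ commutes with $\sld$, so it acts on $U$ through a representation $\rho$ on $W_0$, with $\rho(Z)=0$. By the Jacobi identity, $\rho(X)-\frac12\chi(X)$ is skew. We have shown that
\[
\LL=(\sld\oplus\fm)\ltimes_\omega U,\qquad\fn=\R(\se-\kappa Z)\oplus(\eps_+\otimes W_0).
\]
In particular $\fj=\sld\oplus U\oplus\R Z$.

Suppose that $\fr=\fk$. Let $\fy$ be the subalgebra spanned by $\sff$ and the elements $\widehat X=X+\frac12\chi(X)\sh$ with $X\in\fm$. These elements form a copy of $\fm$, equal to $\fy\cap\FF$, and $[\widehat X,\sff]=-\chi(X)\sff$. Let $g_0$ be the restriction of the metric to $\fy/\fk\subset V$. Then $g_0(Z,Z)=0$ and $g_0(Z,\sff)=1$, so we have a base of the required kind, with $\sff$ in the role of $Q$. By Subsection \ref{ss:defS} and Lemma \ref{lem:metric}, the metric on $V$ is the required one.
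\end{proof}

\section{Infinitesimal vs.\ global}\label{sec:global}

\subsection{Closed pairs}

\begin{lemma}\label{lem:codim}
Let $\I\subset\FF\subset\LL$ be Lie algebras, with $\FF$ of codimension one in $\LL$. Then $(\LL,\I)$ is closed if and only if $(\FF,\I)$ is.
\end{lemma}

\begin{proof}
Let $\widetilde L$ be the simply connected group of $\LL$, and $F$ the connected subgroup of $\FF$. By Lie's theorem, $F$ is the identity component of a stabilizer for an action of $\widetilde L$ on the projective line. So $F$ is closed. The quotient $\widetilde L/F$ is a simply connected curve, hence contractible, and so $F$ is simply connected.
\end{proof}

\begin{proposition}\label{prop:closed}
Consider data as in Subsection \ref{ss:families}, without assuming that the pair $(\fl,\fk)$, or $(\fy,\fk)$, is closed. Then $(\LL,\I)$ is closed if and only if that pair is closed.
\end{proposition}

\begin{proof}
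Consider first the warped type. If $\dim T=2$, let $e_+\in T$ be lightlike, and apply Lemma \ref{lem:codim} twice to
\[
\fl\oplus\so(T)\ \subset\ \fl\oplus\so(T)\oplus\R e_+\ \subset\ \LL.
\]
If $\dim T\ge3$, the simply connected group of $\LL$ is the semidirect product of those of $\fl$ and $\so(T)\oplus T$. The subgroup of $\I$ is the product of those of $\fk$ and $\so(T)$. The latter is closed, being the identity component of the stabilizer of a point of a space form.

In the other two types, $\I$ lies in the subalgebra $\FF=\fb\ltimes_\omega U$ of codimension one. Here $\fb=\fm$ in the Heisenberg type, and $\fb=(\R\sh\oplus\R\se)\oplus\fm$ in the Schr\"odinger type. By Lemma \ref{lem:codim}, we have to compare $(\FF,\I)$ with $(\fm,\fk)$.

Let $B$ be the simply connected group of $\fb$. Divide the semidirect product of $B$ with the Heisenberg group by the closed normal subgroup $\exp\R(Z-Z')$. Each coset meets $B\times\exp U$ exactly once. So the quotient is the simply connected group of $\FF$, and $(b,u)\mapsto b\exp u$ identifies it with $B\times U$. The subgroup of $\I$ becomes $B_1\times(\I\cap U)$, where $B_1\subset B$ is generated by $\I\cap\fb$.

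Let $B_\fm$ be the simply connected group of $\fm$, and $K$ the subgroup generated by $\fk$. In the Heisenberg type, $B=B_\fm$ and $B_1=K$. In the Schr\"odinger type, $B_1$ is the image of $\R\times K$ under the closed embedding
\[
\R\times B_\fm\to B,\qquad (t,m)\mapsto(\exp t\se,\ m\exp(-\kappa tZ)).
\]
In both cases $B_1$ is closed if and only if $K$ is.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Propositions \ref{prop:def} and \ref{prop:closed}, every set of data defines a simply connected homogeneous Lorentzian manifold. Its isotropy group is unbounded in $\mathrm O(V)$, so it is non-proper.

Conversely, let $M$ be non-proper, with Killing algebra $\LL$, and apply Lemma \ref{lem:iso}. In case (a), Section \ref{sec:red} gives data of warped type. In case (b) with $\fr=\fk$, Propositions \ref{prop:H} and \ref{prop:S} give data of Heisenberg or Schr\"odinger type.

In case (b) with $A\in\I$, the line $\R Z$ is still an ideal, by Propositions \ref{prop:Hideal} and \ref{prop:S}. Its character $\chi$ vanishes on $\fk\ltimes\fn$, and $\chi(A)=1$ because $Ap=p$. So $\ker\chi$ is an ideal of codimension one with $\ker\chi+\I=\LL$. The corresponding connected normal subgroup is transitive, and its isotropy algebra is $\fk\ltimes\fn$. We apply the previous case to it.

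In every case the pair we used comes from a transitive action on the simply connected manifold $M$. So it is closed, and $M$ is the space it defines. By Proposition \ref{prop:closed}, the pair $(\fl,\fk)$ or $(\fy,\fk)$ is closed too. \qed

\subsection{Proof of the corollaries}

If $I$ is compact, then $\I$ has no non-zero nilpotent element, it is totally reducible on $V$ and on $\LL$, and $L$ preserves a Riemannian metric. So we may assume that Lemma \ref{lem:iso} applies.

In case (a), the nilpotent elements of $\I$ span $0$ if $\dim T=2$. Otherwise they span $\so(T)$, which generates the ideal $\fj$ of Section \ref{sec:red}. In case (b) they form $\fn$, and $\fj$ is given by Propositions \ref{prop:Hideal} and \ref{prop:S}. A Lie algebra whose derived algebra is a central line is $\heis_{2d+1}\oplus\R^r$. This proves Corollary \ref{cor:ideal}.

In case (a), $\I$ is totally reducible on $V$, and also on $\LL$ by \eqref{eq:jet}. In case (b), the connected isometry group multiplies $Z$ by non-zero constants, so $Z$ is lightlike and non-zero everywhere. The invariant distribution $Z^\perp$ is integrable because $\FF$ is a subalgebra. This proves Corollary \ref{cor:null}.

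Finally, let $\fg\subset\LL$ be the image of the Lie algebra of $G$. It has no subalgebra of codimension one, and $\fg+\I=\LL$. So $\I$ lies in no subalgebra of codimension one of $\LL$. This excludes case (b), and case (a) with $\dim T=2$. In the remaining case, $\chi$ extends to a character of $\LL$ which vanishes on $\I$, so $\chi=0$. Then $\LL=\fl\oplus\fj$ is a direct sum of ideals and $M$ is a direct product. This proves Corollary \ref{cor:groups}. \qed

\section{Geodesic completeness}

We use the Euler--Arnold form of the geodesic equation. Write a curve in $M$ as $\gamma(t)=l(t)o$, with $l(t)$ in the group of $\LL$. Put $v=l^{-1}\dot l\in\LL$, and let $\mu=\la v\bmod\I,\cdot\ra$, a linear form on $\LL$ vanishing on $\I$. The curve is a geodesic if and only if $\la\dot\gamma,X\ra$ is constant for all $X\in\LL$, that is,
\begin{equation}\label{eq:EA}
\dot\mu(X)=\mu([v,X])\qquad(X\in\LL).
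\end{equation}
Any smooth $v(t)$ integrates to a curve $l(t)$ on the same interval. So a solution $(v,\mu)$ of \eqref{eq:EA} gives a geodesic defined on the same interval. One way to obtain solutions is to fix a linear section $s:\LL/\I\to\LL$ and take $v=s(\mu^\sharp)$, where $\mu^\sharp$ is the vector dual to $\mu$. Then \eqref{eq:EA} is an ordinary differential equation for $\mu$. We now prove Theorem \ref{thm:complete}.

\subsection{Warped type}
Write $v=y+x$ with $y\in\fl$ and $x\in T$, and let $\eta=\mu|_\fl$. For $X\in\fl$ and $x'\in T$, \eqref{eq:EA} reads
\[
\dot\eta(X)=\eta([y,X])-\chi(X)\la x,x\ra,\qquad \la\dot x,x'\ra=\chi(y)\la x,x'\ra+\eta(\xi)\vol(x,x').
\]
If $\chi=0$, the Euclidean norm of $\eta$ is constant. So $x$ satisfies a linear equation with bounded coefficients, and solutions exist for all time.

Suppose that $\chi\ne0$, and let $k=|\chi|^2>0$. Note that $\chi(\xi)=0$, by \eqref{eq:W} with $X=\xi$. Choose $x_0\in T$ with $\la x_0,x_0\ra=-k$. Then $\eta=r\chi$, $x=rx_0$ is a solution whenever $\dot r=kr^2$. So $\chi(y)=kr$ can blow up in finite time. This quantity is the value on $\dot\gamma$ of the invariant $1$-form defined by $\chi$. Hence the geodesic is incomplete.

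\subsection{Heisenberg and Schr\"odinger types}
Since $\R Z$ is an ideal, $\mu(Z)$ satisfies a linear equation. So it vanishes either always or never.

\emph{Geodesics with $\mu(Z)=0$ are complete, both in $M$ and in $Y$.} Choose $s$ so that it lifts the class of $Z$ to $Z$. The vector $\mu^\sharp$ lies in $Z^\perp$ and has constant length, so it is bounded modulo $\R Z$. Thus $v=v_1+rZ$ with $v_1$ bounded. Since $\mu\circ\ad Z=0$, the equation is $\dot\mu=\mu\circ\ad v_1$, which is linear with bounded coefficients.

\emph{Geodesics with $\mu(Z)\neq0$ correspond.} In both types, Section \ref{sec:def} gives $\LL=\fy\oplus\fn\oplus\fw$ and $[\fn,\fy]\subset\fn\oplus\fw$. The bracket of $\fy$ is the $\fy$-component of the bracket of $\LL$. By \eqref{eq:N}, a vector not orthogonal to $Z$ is moved into $\fy/\fk$ by a unique element of $\exp\fn$, which depends smoothly on the vector. So any geodesic of $M$ with $\mu(Z)\ne0$ has a lift $l(t)$ for which
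\[
v=y+n,\quad y\in\fy,\quad n\in\fn,\qquad\mu|_{\fn\oplus\fw}=0.
\]
Put $\eta=\mu|_\fy$. For $X\in\fy$, equation \eqref{eq:EA} becomes $\dot\eta(X)=\eta([y,X]_\fy)$. This is the geodesic equation of $Y$.

Conversely, take a solution $(y,\eta)$ for $Y$ with $\eta(Z)\ne0$, and extend $\eta$ by zero on $\fn\oplus\fw$ to a form $\mu$. For any $n(t)\in\fn$, equation \eqref{eq:EA} with $v=y+n$ holds for $X\in\fy\oplus\fn$. For $X\in\fw$ it reads $\mu([n,X])=-\mu([y,X])$. This has a unique solution $n(t)$, because by \eqref{eq:N} the pairing $(n,X)\mapsto\mu([n,X])$ on $\fn\times\fw$ is non-degenerate.

So, for corresponding initial velocities, the geodesics of $M$ and of $Y$ have the same maximal interval. This proves Theorem \ref{thm:complete}. \qed

\section{Further remarks}

\subsection{Examples in coordinates}

In the Heisenberg type with $\dim\fy=2$ and $\fk=0$, the algebra $\LL$ is an extension of $\heis_{2d+1}$ by one derivation. These are the homogeneous plane waves \cite{BO}; see \cite{ABZ} for $d=1$. The base is the Minkowski plane or a half-plane, according to whether $\fy$ is abelian or not. This accounts for the complete and the incomplete families of waves.

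Here is an example with a non-zero twist. Let $(N,g_N)$ be a Riemannian homogeneous space with a Killing field $\xi\neq0$ which commutes with a transitive group, such as the Hopf field on $S^3$. For $a\in\R$, consider on $\R^3\times N$ the metric
\[
2\,du\,dv+dx^2+ax^2du^2+g_N(dy+x\xi\,du,\ dy+x\xi\,du).
\]
If $b(u)$ and $B(u)$ satisfy $b''=ab$ and $B'=b$, then $b\,\partial_x-b'x\,\partial_v-B\xi$ is a Killing field. Together with $\partial_v$, these fields span $\heis_3\oplus\R$. Those with $b(0)=B(0)=0$ vanish where $u=x=0$, and give the nilpotent isotropy. With $Q=\partial_u$, the image of $\sigma$ is $\R\xi$.

In the Schr\"odinger type with $\fm=\R Z$, the Maurer--Cartan form in the chart $\exp(u\sff)\exp(\eps_-\otimes x)\exp(s\sh)\exp(vZ)$ gives the metric
\[
2\kappa\,ds^2+e^{2s}\big(|dx|^2+2\,du\,dv\big)+g_0(Q,Q)\,e^{4s}du^2.
\]
These are the Schr\"odinger spacetimes of \cite{Son,BM}, together with anti-de Sitter space when $g_0(Q,Q)=0$. The base is the Minkowski plane, so the homogeneous spaces are complete.

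\subsection{Dimension three}

The warped type with $\dim T=3$ gives the space forms. For $\dim T=2$ we have $\fl=\R$. If $\chi\ne0$ we obtain the Poincar\'e half-space of anti-de Sitter geometry. If $\chi=0$ and $\xi=0$ we obtain products. If $\xi\ne0$ we obtain the metrics with hyperbolic isotropy on the Heisenberg group ($c=0$) and on $\widetilde{\mathrm{SL}}(2,\R)$ ($c\ne0$). The Heisenberg type gives the plane waves. The Schr\"odinger type gives the metrics with nilpotent isotropy on $\widetilde{\mathrm{SL}}(2,\R)$. This agrees with the hyperbolic and nilpotent cases found in \cite{CFZ} and \cite{ABZ}.

\subsection{Coverings}

If a homogeneous Lorentzian manifold is non-proper but not simply connected, its universal cover is homogeneous and has an isotropy group at least as large. So the universal cover is one of the spaces of Theorem \ref{thm:main}.

\end{document}
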